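\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[dvipsnames]{xcolor}
\usepackage[colorlinks=true,linkcolor=magenta!70!black,citecolor=blue!60!black,urlcolor=blue!60!black]{hyperref}
\setlist[enumerate]{itemsep=3pt,topsep=4pt,leftmargin=2.3em,label=(\roman*)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{openq}{Open Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\fpt}{\textnormal{\textsf{FPT}}}
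\newcommand{\wone}{\textnormal{\textsf{W[1]}}}
\newcommand{\wtwo}{\textnormal{\textsf{W[2]}}}
\newcommand{\ETH}{\textnormal{\textsf{ETH}}}
\newcommand{\PIH}{\textnormal{\textsf{PIH}}}
\DeclareRobustCommand{\Clique}{\textnormal{\textsc{Clique}}}
\DeclareRobustCommand{\SetCover}{\textnormal{\textsc{SetCover}}}
\DeclareRobustCommand{\CSP}{\textnormal{\textsc{CSP}}}
\title{Logarithmic FPT Inapproximability for $k$-\SetCover{}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that it is $\wone$-hard to approximate $k$-\SetCover{} within a factor of $\frac{\log N}{g(k)}$, for every computable, nondecreasing and unbounded function $g$. Here $N$ is the number of sets plus the number of elements. This removes the $\log\log N$ loss from the bounds in (Guruswami and Ren, 2026) and (Lin and Zheng, 2026), and answers a question from the latter paper.

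\smallskip
Under the parameterized inapproximability hypothesis (\PIH{}), we obtain the sharp threshold: no FPT algorithm achieves the factor $(1-\eps)\ln N$, so the greedy algorithm is optimal even in its leading constant. A hypothesis of this kind is necessary. If the search form of \PIH{} fails, then randomized FPT algorithms achieve the factor $1+\eps\ln N$ for every $\eps>0$.

\smallskip
Both hardness reductions are deterministic and many-one. They first lift a $k$-\Clique{} instance to a graph whose small subgraphs are all sparse. A small family of cliques in the lifted graph can be peeled apart, and the peeling gives a short certificate that the family is not a cover.
\end{abstract}

\section{Introduction}\label{sec:intro}

In \SetCover{}, we are given a family $\mathcal S$ of subsets of a universe $U$ and wish to cover $U$ with as few of them as possible. We write $N=|\mathcal S|+|U|$. In polynomial time, the best possible approximation factor is known up to lower-order terms. The greedy algorithm achieves $1+\ln|U|$~\cite{johnson,chvatal}, and achieving $(1-\eps)\ln|U|$ is $\mathsf{NP}$-hard~\cite{feige98,mos15,ds14}.

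The picture is less complete when the optimum is a small parameter $k$ and we allow fixed-parameter tractable (FPT) running time, that is, $f(k)N^{O(1)}$ for a computable function $f$. The exact problem is $\wtwo$-complete~\cite{df99}. Chen and Lin~\cite{cl16} showed that every constant factor is $\wone$-hard, which was later strengthened to $\wtwo$-hardness~\cite{lrsw23}. Karthik, Laekhanukit, and Manurangsi~\cite{klm19} proved $\wone$-hardness for the factor $(\log N)^{1/\poly(k)}$, and Lin~\cite{lin19} gave a simpler reduction with better parameters. Recently, Guruswami and Ren~\cite{gr26}, Lin and Zheng~\cite{lz26}, and Karthik~\cite{k26} independently reached the factor $\Omega_k(\log N/\log\log N)$.\footnote{Theorem~1.1 of~\cite{gr26} is stated with the factor $\log n/\log\log n$, where $n=|\mathcal S|$, and its reduction separates optimum $k$ from optimum $\log n/\log\log n$. Our Theorem~\ref{thm:w1} implies both forms.} This leaves a factor of $\log\log N$, and a function of $k$, between hardness and the greedy algorithm. Lin and Zheng ask whether the former can be removed.

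\begin{openq}[{\cite[Section~1.3]{lz26}}]\label{q:lz}
Is there a computable function $f$ for which approximating $k$-\SetCover{} within $\frac{\log N}{f(k)}$ is $\wone$-hard?
\end{openq}

\paragraph{Our results.}
The answer to Open Question~\ref{q:lz} is yes, and the function may grow arbitrarily slowly.

\begin{theorem}\label{thm:w1}
Let $g:\mathbb N\to\mathbb N_{\ge1}$ be computable, nondecreasing and unbounded. Approximating $k$-\SetCover{} within a factor of $\frac{\log N}{g(k)}$ is $\wone$-hard under deterministic many-one FPT reductions.
\end{theorem}

Since we may assume $k\le N$, this also rules out the factor $\log N/g(N)$. In this effective sense, no $o(\log N)$-approximation runs in FPT time unless $\wone=\fpt$.

The strongest statement one could hope for is that FPT time gives no advantage over the greedy algorithm. We prove this under the parameterized inapproximability hypothesis (\PIH{})~\cite{lrsz20}, which says that parameterized 2-\CSP{} with some constant gap is not FPT.

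\begin{theorem}\label{thm:pih}
Assuming \PIH{}, for every $\eps\in(0,1)$, no FPT algorithm approximates $k$-\SetCover{} within a factor of $(1-\eps)\ln N$.
\end{theorem}

Both theorems also hold for $k$-\textsc{DominatingSet} on $N$-vertex graphs, by the usual reduction that adds a clique on $\mathcal S$ to the incidence graph. Table~\ref{tab:comparison} compares them with earlier work.

\begin{table}[htbp]
\centering\small
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{c|c|c}
\textbf{Assumption}&\textbf{Factor ruled out in FPT time}&\textbf{Reference}\\\hline
$\wtwo\ne\fpt$&every constant&\cite{lrsw23}\\\hline
&$(\log N)^{1/\poly(k)}$&\cite{klm19,lin19}\\
$\wone\ne\fpt$&$\Omega_k(\log N/\log\log N)$&\cite{gr26,lz26,k26}\\
&$\log N/g(k)$, for any $g\to\infty$&Theorem~\ref{thm:w1}\\\hline
\PIH{}&$(1-\eps)\ln N$&Theorem~\ref{thm:pih}
\end{tabular}
\caption{Hardness of approximating $k$-\SetCover{}. The greedy algorithm achieves $1+\ln N$.}
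\label{tab:comparison}
\end{table}

We do not obtain the factor $(1-\eps)\ln N$ from $\wone\ne\fpt$ alone. The next theorem shows that doing so amounts to proving a form of \PIH{}. The implication from (i) to (ii) is a consequence of the reduction of Karthik, Lee, and Manurangsi~\cite{klm24} for maximum coverage. The new implication is from (iii) to (i).

\begin{theorem}\label{thm:equiv}
The following are equivalent, where ``algorithm'' means a bounded-error randomized FPT algorithm.
\begin{enumerate}
\item For every $\eps>0$, some algorithm finds an assignment of value at least $1-\eps$ in every satisfiable parameterized 2-\CSP{} instance.
\item For every $\eps>0$, some algorithm finds a cover of size at most $k(1+\eps\ln|U|)$ whenever a cover of size at most $k$ exists.
\item For some $\eps\in(0,1)$, some algorithm finds a cover of size at most $k\max\{1,(1-\eps)\ln N\}$ whenever a cover of size at most $k$ exists.
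\end{enumerate}
\end{theorem}

Thus, for randomized algorithms that output a cover, one of our two lower bounds is tight. If (i) fails, the threshold is $\ln N$. If (i) holds, the function $g$ in Theorem~\ref{thm:w1} cannot be replaced by any constant.

To our knowledge, it is open whether $\wone\ne\fpt$ implies \PIH{}. The hypothesis was derived from \ETH{} in~\cite{glrsw25}, but a refutation of \ETH{} has since been announced~\cite{openai26}. We use neither \ETH{} nor its refutation.

\paragraph{Proof overview.}
As in~\cite{gr26}, we view an instance as a monotone CNF. Our variables are the $r$-cliques of a $k$-partite graph, for a constant $r$, and the intended solution consists of the $m=\binom kr$ subcliques of a $k$-clique. A clause falsified by a set $X$ of $h$ variables is a certificate that $X$ is not a solution. The length of these certificates is the logarithm of the number of clauses. In~\cite{gr26,lz26}, the certificate is a hashed copy of $X$, which takes $\Theta_k(\log h)$ bits per variable. This is the source of the $\log\log N$ loss. We need $O_k(1)$ bits per variable for Theorem~\ref{thm:w1}, and only $(1+\eps)/m$ nats per variable for Theorem~\ref{thm:pih}.

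We first change the graph (Section~\ref{sec:sparse}). We attach auxiliary coordinates to the vertices and impose one polynomial equation on each edge. A character sum estimate shows that every $k$-clique survives. If the polynomial is generic, a small subgraph cannot satisfy more equations than it has coordinates, so it has average degree $O(k)$. As a result, every small family of $r$-cliques has a subclique of constant size that only $O(k)$ vertices extend within the family.

For Theorem~\ref{thm:w1}, such a subclique needs only a template of size $O_k(1)$ to show that it does not extend to a solution. These templates dispose of half of $X$, and we repeat on the other half. The total length is a geometric sum (Section~\ref{sec:w1}).

For Theorem~\ref{thm:pih}, the certificate must ignore almost all of $X$. It picks $r-1$ parts of the graph. For each $(r-1)$-clique on those parts, it points to a further part in which $X$ offers no extension. This step is Feige's partition system~\cite{feige98}, and it costs about $h/m$. It fails on the few cliques that extend into many parts. For those, the certificate follows each extension, drops another vertex, and tries again. Local sparsity and the gap make this branching process die out so quickly that it adds only $\eps h/m$ to the cost (Section~\ref{sec:pih}).

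\paragraph{Related techniques.}
Unsatisfiable templates come from~\cite{gr26}, and correspond to the acceptance families of~\cite{lz26}. Composing a clique instance with an algebraic graph goes back to Lin~\cite{lin18}, and random polynomials were used for this purpose in~\cite{bkn21}. We find a generic polynomial by a dimension count in the style of Heintz and Schnorr~\cite{hs80}. The halving rounds resemble the protocol of H\aa stad and Wigderson~\cite{hw07} for disjointness of small sets. The enumeration of clauses adapts the splitters of Naor, Schulman, and Srinivasan~\cite{nss95}.

\section{Preliminaries}\label{sec:prelim}

We write $\log$ for the logarithm to base $2$.

\begin{definition}[\SetCover{}]
We identify a \SetCover{} instance with the monotone CNF $C$ that has a variable for each set and a clause for each element. A set $X$ of variables \emph{satisfies} $C$ if it meets every clause. The least size of such a set is $\OPT(C)$, which is $+\infty$ if there is none. Approximating $k$-\SetCover{} within a factor $\rho=\rho(k,N)$ means distinguishing $\OPT(C)\le k$ from $\OPT(C)>k\max\{1,\rho\}$.
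\end{definition}

\begin{definition}[$k$-\Clique{}]
An instance is a $k$-partite graph $G$ with parts $V_1,\dots,V_k$, and the question is whether $G$ has a $k$-clique. The \emph{type} of $v\in V_i$ is $\tp(v)=i$, and the type of a clique is the set of types of its vertices. A \emph{transversal} is a vertex set with at most one vertex in each part. For $Y\subseteq V(G)$, let $\val(Y)$ be the largest number of edges spanned by a transversal inside $Y$, divided by $k^2$.
\end{definition}

This is the multicolored form of $k$-\Clique{}, which is $\wone$-hard~\cite{df99}. When we say that the number $n$ of vertices is \emph{large}, we mean that it exceeds a suitable computable function of $k$. An FPT reduction can ensure this by adding isolated vertices.

\begin{definition}[Parameterized 2-\CSP{}]
An instance has a set $V$ of variables, an alphabet $\Sigma$, and a list of constraints. The $i$-th constraint consists of distinct variables $u_i,v_i$ and a relation $R_i\subseteq\Sigma^2$. The \emph{value} of an assignment $\alpha:V\to\Sigma$ is the fraction of indices $i$ with $(\alpha(u_i),\alpha(v_i))\in R_i$. The parameter is the number of variables plus the number of constraints.
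\end{definition}

We allow parallel constraints. The standard expander replacement~\cite{py91} removes them at a constant-factor loss in the gap.

\begin{hypothesis}[\PIH{}~\cite{lrsz20,glrsw25}]
For some $\eps_0>0$, no FPT algorithm distinguishes satisfiable 2-\CSP{} instances from those in which every assignment has value at most $1-\eps_0$.
\end{hypothesis}

We need a dense form of \PIH{} with small soundness. A two-prover game is a \emph{projection game} if, for each pair of questions and each answer of the first prover, at most one answer of the second prover is accepted.

\begin{lemma}[Parallel repetition~\cite{rao11,ds14}]\label{lem:rep}
If a projection game has value at most $1-\beta$, then its $t$-fold repetition has value at most $2^{-\Omega(\beta^2t)}$. The implied constant is absolute.
\end{lemma}

The next proof spreads each label over many vertices with an error-correcting code, in the spirit of~\cite{klm19,kn21}.

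\begin{lemma}\label{lem:dense}
Fix rational $\eps_0,\delta\in(0,1)$ and an integer $k_0$. There is an FPT reduction from a 2-\CSP{} instance $\Gamma$ to a $k$-partite graph $G_0$, with $k\ge k_0$, such that:
\begin{enumerate}
\item if $\Gamma$ is satisfiable, then $G_0$ has a $k$-clique;
\item from a transversal of $G_0$ spanning more than $\delta k^2$ edges, one can compute in FPT time an assignment for $\Gamma$ of value greater than $1-\eps_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the game that picks a random constraint and a random one of its two variables. The first prover gives a pair of labels satisfying the constraint, and the second must give the matching label for the variable. This is a projection game. If all assignments have value at most $1-\eps_0$, then the game has value at most $1-\eps_0/2$. By Lemma~\ref{lem:rep}, there is a constant $t\ge k_0$ such that $t$ repetitions bring any such value down to at most $\delta^3/4$. Regard the repeated game as a 2-\CSP{} $\Gamma'$ with alphabet $\Sigma'=\Sigma^{2t}$, constraints $(u_i,v_i,R_i)_{i\in[k]}$, and a set $V'$ of at most $2k$ variables. Note that $k\ge2^t\ge k_0$.

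Put $\zeta=\delta^2/4$, and let $p$ be the least prime with $p\ge\max\{k,|\Sigma'|^{1/(\zeta k)}\}$. Polynomials of degree at most $\zeta k$ give a Reed--Solomon encoding $\operatorname{Enc}:\Sigma'\to\F_p^k$ in which distinct codewords agree in at most $\zeta k$ positions. Part $i$ of $G_0$ consists of the triples $(a,b,y)$ with $(a,b)\in R_i$ and $y:V'\to\F_p$. There are at most $(2k)^{2k}|\Sigma'|^{2/\zeta}$ choices of $y$, so $G_0$ has FPT size. A vertex $(a,b,y)$ in part $i$ \emph{accepts} a vertex $(a',b',y')$ in part $j\ne i$ if
\[
 y'(u_i)=\operatorname{Enc}(a)_j\qquad\text{and}\qquad y'(v_i)=\operatorname{Enc}(b)_j.
\]
Two vertices are adjacent if each accepts the other. A satisfying assignment $\alpha$ of $\Gamma'$ gives the clique with vertices $(\alpha(u_j),\alpha(v_j),y_j)$, where $y_j(u)=\operatorname{Enc}(\alpha(u))_j$. This proves (i).

For (ii), let $(a_j,b_j,y_j)$ be the vertex of the transversal in part $j$, if there is one. Let $\Sigma_0\subseteq\Sigma$ consist of the at most $4tk$ labels that occur in the tuples $a_j,b_j$. For $u\in V'$, let $\mathcal L(u)$ be the set of $a\in\Sigma_0^{2t}$ such that $\operatorname{Enc}(a)_j=y_j(u)$ for at least $\delta k$ indices $j$. If $\mathcal L(u)$ contained $d=\lceil2/\delta\rceil$ labels, inclusion--exclusion would give $1\ge d\delta-\binom d2\zeta\ge3/2$. Hence $|\mathcal L(u)|<2/\delta$.

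More than $\delta k$ vertices of the transversal have at least $\delta k$ neighbors in it. For such a vertex in part $i$, we have $a_i\in\mathcal L(u_i)$ and $b_i\in\mathcal L(v_i)$. A random choice from each nonempty list therefore has expected value greater than $\delta^3/4$ in $\Gamma'$. By the choice of $t$, the restriction of $\Gamma$ to the alphabet $\Sigma_0$ has an assignment of value greater than $1-\eps_0$. We find it by exhaustive search.
\end{proof}

We also use the following two known results.

\begin{lemma}[{Deligne~\cite[Th\'eor\`eme~8.4]{deligne}}]\label{lem:deligne}
Let $f\in\F_p[z_1,\dots,z_t]$ have degree $D$ not divisible by $p$. Suppose that its homogeneous part of degree $D$ defines a smooth projective hypersurface. Then, for every nontrivial additive character $\psi$ of $\F_p$,
\[
 \Bigl|\sum_{z\in\F_p^t}\psi(f(z))\Bigr|\le(D-1)^tp^{t/2}.
\]
\end{lemma}

\begin{lemma}[Hash families~\cite{ayz,nss95}]\label{lem:hash}
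For a finite set $\Omega$ and an integer $t\ge2$, one can construct in time $\poly(|\Omega|,t)$ a family $\Phi(\Omega,t)$ of $t^{O(1)}\log(|\Omega|+2)$ maps $\Omega\to[t^2]$ such that every subset of size at most $t$ is mapped injectively by one of them.
\end{lemma}

Our clauses will be indexed by maps $\Omega\to\Sigma$, for suitable finite sets $\Omega$ and $\Sigma$. A \emph{box} is a product $B=\prod_{\omega\in\Omega}B_\omega$ with $B_\omega\subseteq\Sigma$. Its \emph{width} is the number of restricted coordinates, namely those with $B_\omega\ne\Sigma$. Its \emph{measure} under a distribution $\mu$ on $\Sigma$ is $\prod_\omega\mu(B_\omega)$.

\begin{lemma}[Hitting boxes]\label{lem:box}
Let $t\ge2$ and $1\le R\le2^{t^2}$ be integers, let $|\Sigma|\le t^{1/4}$, and let $\mu$ have rational probabilities. There is a set $\mathcal F\subseteq\Sigma^\Omega$ of size at most
\[
 R\cdot2^{O(t^{11/12})}\log(|\Omega|+2)
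\]
that meets every box of width at most $t$ and measure at least $1/R$. It can be constructed in time polynomial in this bound, $|\Omega|$, and the description length of $\mu$.
\end{lemma}
\begin{proof}
We follow the splitting method of~\cite{nss95}. Put $b=\lceil t^{1/3}\rceil$ and $d=\lceil t/b\rceil$. There are at most $2^{|\Sigma|b^2}=2^{O(t^{11/12})}$ boxes in $\Sigma^{[b^2]}$, so we can list them. In any collection of boxes of measure at least $2^{-a}$, some point lies in a $2^{-a}$ fraction of the boxes. For each integer $0\le a\le t^2$, greedy selection thus gives a set $\mathcal F_a\subseteq\Sigma^{[b^2]}$ of size at most $2^a|\Sigma|b^2$ that meets all such boxes.

Choose in all possible ways a map $\phi\in\Phi(\Omega,t)$, a partition of $[t^2]$ into possibly empty intervals $I_1,\dots,I_d$, maps $\phi_j\in\Phi([t^2],b)$, integers $0\le a_j\le t^2$ with $\sum_ja_j\le\log R+d$, and points $f_j\in\mathcal F_{a_j}$. For each choice, put into $\mathcal F$ the map
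\[
 f(\omega)=f_j(\phi_j(\phi(\omega))),\qquad\text{where }\phi(\omega)\in I_j.
\]
There are at most $R\,t^{O(d)}\log(|\Omega|+2)$ choices, which is within the stated bound.

Given a box as in the statement, take $\phi$ injective on its restricted coordinates. Take intervals that each contain at most $b$ of their images, and take $\phi_j$ injective on the images in $I_j$. The restrictions belonging to $I_j$ become a box in $\Sigma^{[b^2]}$ of some measure $\mu_j$, where $\prod_j\mu_j\ge1/R$. Take $a_j=\lceil\log(1/\mu_j)\rceil$ and take $f_j$ in this box. The resulting map $f$ lies in the given box.
\end{proof}

\section{A Reduction from $k$-\Clique{} to Locally Sparse $k$-\Clique{}}\label{sec:sparse}

\begin{lemma}\label{lem:sparse}
There are an absolute integer constant $c_0$ and a deterministic polynomial-time algorithm with the following property. The input is a $k$-partite graph $G_0$ on $n$ vertices and an integer $s$, where $k,s\ge2$ and $(ks)^{c_0}\le\log n$. The output is a $k$-partite graph $G$ on at most $n^5$ vertices and a type-preserving homomorphism $\pi:G\to G_0$ such that:
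\begin{enumerate}
\item $G$ has a $k$-clique if and only if $G_0$ does;
\item every set $Y$ of at most $s$ vertices of $G$ spans at most $4k|Y|$ edges.
\end{enumerate}
\end{lemma}

\paragraph{The construction.}
Take a prime $p$ with $n^{1/k}\le p\le2n^{1/k}$, and identify $V(G_0)$ with a subset of $\F_p^k$. Since $\log p\ge(ks)^{c_0-1}$, we can choose $c_0$ so that $p$ exceeds each of the bounds of the form $2^{\poly(ks)}$ that appear below. Put
\[
 K=4k,\qquad D=Ks+1,\qquad\Lambda=KD^2,\qquad M=\Lambda D.
\]
The vertices of $G$ are the points $(v,z)\in V(G_0)\times\F_p^{k\times3}\subseteq\F_p^K$. We set $\pi(v,z)=v$ and $\tp(v,z)=\tp(v)$. There are $np^{3k}\le8^kn^4\le n^5$ vertices. For $i\in[k]$, define
\[
 Q_i(v,z)=z_{i,1}^D+z_{i,2}^D+z_{i,3}^D.
\]
For a vector $\mathbf c\in\F_p^M$, to be chosen later, define a polynomial of degree less than $D$ on $\F_p^{2K}$ by
\[
 P_{\mathbf c}(y)=\sum_{\lambda=1}^{\Lambda}\sum_{e=0}^{D-1}c_{\lambda,e}\,\ell_\lambda(y)^e,
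 \qquad\text{where }\ell_\lambda(y)=\sum_{j=1}^{2K}\lambda^{j-1}y_j.
\]
Vertices $a$ and $b$ with $\tp(a)<\tp(b)$ are adjacent in $G$ if
\[
 \pi(a)\pi(b)\in E(G_0)\qquad\text{and}\qquad P_{\mathbf c}(a,b)=Q_{\tp(a)}(b).
\]

\paragraph{Preserving cliques.}
We prove (i) for every $\mathbf c$. A clique of $G$ projects to a clique of $G_0$ of the same size. Conversely, let $v_1,\dots,v_k$ be a clique of $G_0$ with $\tp(v_i)=i$. Suppose that we have lifted $v_1,\dots,v_{j-1}$ to a clique $a_1,\dots,a_{j-1}$ of $G$. We need a common zero of the polynomials
\[
 f_i(z)=Q_i(v_j,z)-P_{\mathbf c}(a_i,(v_j,z)),\qquad i<j.
\]
For a nontrivial additive character $\psi$, the fraction of points $z$ that are common zeros equals
\[
 p^{-(j-1)}\sum_{\xi\in\F_p^{j-1}}\E_z\,\psi\Bigl(\sum_{i<j}\xi_if_i(z)\Bigr).
\]
The term $\xi=0$ of the sum is $1$. Suppose that $\xi$ has support of size $t\ge1$, and fix the rows of $z$ outside this support. In the remaining $3t$ variables, $\sum_i\xi_if_i$ has degree $D$, and its leading form is diagonal with all coefficients nonzero. This form is smooth because $p>D$. By Lemma~\ref{lem:deligne}, the term has absolute value at most $(D^3p^{-3/2})^t$. The terms with $\xi\ne0$ therefore total at most
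\[
 \sum_{t\ge1}\binom kt p^t(D^3p^{-3/2})^t=(1+D^3p^{-1/2})^k-1<1
\]
in absolute value, since $p>4k^2D^6$. So a common zero exists, and (i) follows by induction.

\paragraph{Local sparsity.}
A \emph{pattern} consists of an integer $t\le s$, a set $F\subseteq[t]^2$ of size $Kt+1$, a map $\theta:[t]\to[k]$, and an index $\lambda\in[\Lambda]$. There are at most $J=s2^{s^2}k^s\Lambda$ patterns. We say that $\mathbf c$ \emph{realizes} a pattern if there are $a_1,\dots,a_t\in\F_p^K$ such that the values $\ell_\lambda(a_u,a_w)$, for $(u,w)\in F$, are distinct, and
\begin{equation}\label{eq:pattern}
 P_{\mathbf c}(a_u,a_w)=Q_{\theta(u)}(a_w)\qquad\text{for all }(u,w)\in F.
\end{equation}

If (ii) fails, then $\mathbf c$ realizes a pattern. Indeed, take $t\le s$ vertices and $Kt+1\le D$ edges among them, each directed toward its endpoint of larger type. These edges are distinct points of $\F_p^{2K}$. Two distinct points collide under $\ell_\lambda$ for fewer than $2K$ values of $\lambda$. As $2K\binom D2<\Lambda<p$, some $\lambda\in[\Lambda]$ separates all of them.

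Now fix a pattern. View \eqref{eq:pattern} as a linear system in the $|F|$ unknowns $c_{\lambda,0},\dots,c_{\lambda,|F|-1}$. Its matrix is a Vandermonde matrix. Let $\mathbf y$ list the other entries of $\mathbf c$ and the coordinates of $a_1,\dots,a_t$. This list has
\[
 (M-|F|)+Kt=M-1
\]
entries. Cramer's rule gives polynomials $S_0,\dots,S_M$ in $\mathbf y$, of degree at most $D^2$ and depending only on the pattern, such that every realization satisfies
\[
 S_0(\mathbf y)\ne0\qquad\text{and}\qquad
 \mathbf c=(S_1(\mathbf y),\dots,S_M(\mathbf y))/S_0(\mathbf y).
\]
Put $B=(2MD^2)^M$. We look for a nonzero polynomial $\Psi=\sum_{\mathbf e}\Psi_{\mathbf e}\mathbf c^{\mathbf e}$, with $\mathbf e$ ranging over $\{0,\dots,B-1\}^M$, such that
\[
 \sum_{\mathbf e}\Psi_{\mathbf e}\,S_0^{MB-(e_1+\dots+e_M)}S_1^{e_1}\cdots S_M^{e_M}=0
 \qquad\text{in }\F_p[\mathbf y].
\]
The left side has degree at most $MBD^2$ in $M-1$ variables. So this is a homogeneous linear system with $B^M$ unknowns and at most $(2MBD^2)^{M-1}<B^M$ equations, and a nonzero solution exists. Every $\mathbf c$ that realizes the pattern is a zero of $\Psi$.

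The product of these polynomials over all patterns is nonzero and has degree less than $JB$ in each variable. Since $p>JB$, it is nonzero at some $\mathbf c\in\{1,\dots,JB\}^M$. This vector realizes no pattern, so it gives (ii).

\paragraph{Construction time.}
We compute each $\Psi$ by Gaussian elimination and then try all $(JB)^M$ grid points. This takes $2^{\poly(ks)}$ field operations, which is at most $n$ for a suitable $c_0$. Once $\mathbf c$ is known, we test each pair of vertices for adjacency. This proves Lemma~\ref{lem:sparse}.\qed

\paragraph{Small links.}
Lemma~\ref{lem:sparse} controls vertex sets of size about $(\log n)^{1/c_0}$, but our covers will have size about $\log n$. Passing to cliques of a larger constant size bridges this difference.

Let $X$ be a family of $r$-cliques. A \emph{face} of $X$ is a subset, possibly empty, of a member of $X$. The \emph{link} of a face $\tau$ is the vertex set
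\[
 L_X(\tau)=\{v\notin\tau:\tau\cup\{v\}\text{ is a face of }X\}.
\]
From now on, $q=3c_0+1$ is an absolute constant. For large $n$, the \emph{sparse lift} of $G_0$ is the graph $G$ given by Lemma~\ref{lem:sparse} with $s=\lfloor(\log n)^{1/c_0}/k\rfloor$.

\begin{lemma}\label{lem:link}
Let $n$ be large and $q<r\le k$. Every nonempty family $X$ of at most $\log^2n$ $r$-cliques in the sparse lift has a face $\tau$ with
\[
 |\tau|\le q\qquad\text{and}\qquad|L_X(\tau)|\le8k.
\]
If $\gamma\in(0,1)$ and $\val(\bigcup X)\le\gamma^4/2048$, then $\tau$ can be chosen so that, in addition, $L_X(\tau)$ meets at most $\gamma k$ parts.
\end{lemma}
\begin{proof}
Put $j=3c_0$. If every face of size less than $j$ had a link of size greater than $s$, then more than $s^j$ sequences of $j$ distinct vertices would form faces. There are at most $r^j|X|\le k^j\log^2n$ such sequences, while $s^j\ge(2k)^{-j}\log^3n$. So for large $n$ there is a face $\sigma$ with $|\sigma|<j$ and $|L_X(\sigma)|\le s$.

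This link is nonempty because $|\sigma|<r$. By Lemma~\ref{lem:sparse}(ii), some $v\in L_X(\sigma)$ has at most $8k$ neighbors in $L_X(\sigma)$. The set $Z=L_X(\sigma\cup\{v\})$ consists of such neighbors, so $1\le|Z|\le8k$. This proves the first claim.

For the second claim, it suffices to find $w\in Z$ whose neighbors in $Z$ meet at most $\gamma k$ parts, since we can then take $\tau=\sigma\cup\{v,w\}$. Suppose there is no such $w$. Call a part \emph{crowded} if it contains more than $16/\gamma$ vertices of $Z$. At most $\gamma k/2$ parts are crowded. Let $Z'$ consist of the vertices of $Z$ in the other parts. Every vertex of $Z$ has more than $\gamma k/2$ neighbors in $Z'$. Hence $|Z'|>\gamma k/2$, and $Z'$ spans more than $\gamma^2k^2/8$ edges. Choose a uniformly random vertex of $Z'$ in each part that $Z'$ meets. Each edge inside $Z'$ survives with probability at least $\gamma^2/256$. Thus $\val(Z')>\gamma^4/2048$, a contradiction.
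\end{proof}

\section{A Reduction from $k$-\Clique{} to $k$-\SetCover{}}\label{sec:w1}

Put $r=q+2$. Let $G_0$ be a $k$-partite graph on $n$ vertices, where $k\ge r$ and $n$ is large, and let $G$ be its sparse lift. Define
\[
 m=\binom kr,\qquad\Delta=2^{r+1}(8k)^r,\qquad A=r\Delta,\qquad\kappa=2^r(4+A^2+rA).
\]
These numbers depend only on $k$. Put $h=\lfloor(\log n)/\kappa\rfloor$ and $T=\lfloor\log h\rfloor+1$.

\paragraph{The construction.}
The Boolean variables are the $r$-cliques of $G$. Let $\mathcal T$ be the set of cliques of size at most $q$, including the empty clique. An \emph{annotation} gives each $\tau\in\mathcal T$ a \emph{round} in $[T]$, a \emph{template} $H_\tau$, which is a simple graph on $[A]$, and a naming map $\nu_\tau:V(G)\to[A]$.

We call $\tau$ \emph{marked} if $H_\tau$ has no clique of size $k-|\tau|$. An $r$-clique $x$ is \emph{excused} if it has a marked subset, and every marked $\tau\subseteq x$ whose round is least among the marked subsets of $x$ satisfies
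\[
 \nu_\tau(v)\nu_\tau(w)\in E(H_\tau)\qquad\text{for all distinct }v,w\in x\setminus\tau.
\]
The clause of an annotation is the OR of all variables that are not excused.

We encode annotations as maps from $\Omega=\mathcal T\sqcup(\mathcal T\times V(G))$ to
\[
 \Sigma=[T]\times\{\text{graphs on }[A]\}\times[A].
\]
The first two entries at $\tau$ are its round and its template, and the last entry at $(\tau,v)$ is $\nu_\tau(v)$. Let $\mu$ choose the three entries independently. The last two are uniform, and round $t$ has probability at least $2^{-t}$, with the leftover mass placed on $T$. Apply Lemma~\ref{lem:box} with width $(r+1)2^rh$ and $R=2^{\kappa h}$. Its hypotheses hold for large $n$, since $|\Sigma|=O_k(\log h)$. Let $C$ be the AND of the clauses of the annotations in the resulting set $\mathcal F$.

\paragraph{Completeness.}
Let $K$ be a $k$-clique of $G$. We show that its $m$ subsets of size $r$ satisfy $C$. Suppose that some annotation excuses all of them. Then $K$ has a marked subset. Choose one, $\tau$, of least round. Any two distinct vertices $v,w\in K\setminus\tau$ lie together with $\tau$ in an $r$-subset of $K$, so $\nu_\tau(v)\nu_\tau(w)$ is an edge of $H_\tau$. Hence $H_\tau$ has a clique of size $k-|\tau|$, although $\tau$ is marked. This contradiction shows that $\OPT(C)\le m$.

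\paragraph{Soundness.}
Suppose that $G$ has no $k$-clique, and let $X$ be a family of at most $h$ $r$-cliques. Call a face of $X$ \emph{light} if it has size at most $q$ and lies in at most $\Delta$ members of $X$.

We claim that at least half of the members of $X$ contain a light face. Repeatedly apply Lemma~\ref{lem:link} to the remaining family, and delete all members containing the face it provides, until nothing remains. The faces used are distinct, and each deletes at most $(8k)^r$ members. At most $2^r|X|/\Delta$ of these faces are not light in $X$. Together they delete at most $|X|/2$ members, which proves the claim.

Set $X_1=X$, and obtain $X_{t+1}$ from $X_t$ by deleting every member that contains a light face of $X_t$. The claim gives $|X_t|\le2^{1-t}h$, so $X_{T+1}=\emptyset$. A light face of $X_t$ is no longer a face of $X_{t+1}$, so each face is light for at most one $t$. Define a box by the following requirements on each face $\tau$ of $X$ with $|\tau|\le q$.
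\begin{enumerate}
\item Suppose that $\tau$ is a light face of $X_t$. Then $|L_{X_t}(\tau)|\le A$. Require its round to be $t$. Require $\nu_\tau$ to agree with a fixed injection $L_{X_t}(\tau)\to[A]$. Require the edges of $H_\tau$ to be the images of the edges of $G$ inside $L_{X_t}(\tau)$.
\item If $\tau$ is never light, require $H_\tau$ to be complete.
\end{enumerate}
In case (i), $\tau$ is marked. Indeed, a clique of size $k-|\tau|\ge2$ in $H_\tau$ would come from a clique in the link, and together with $\tau$ this would be a $k$-clique of $G$. In case (ii), $\tau$ is not marked, since $A\ge k$.

Take an annotation in this box and $x\in X_t\setminus X_{t+1}$. The least round of a marked subset of $x$ is exactly $t$. For each marked $\tau\subseteq x$ of that round, $x\setminus\tau$ is a clique inside $L_{X_t}(\tau)$. So $x$ is excused, and $X$ misses the clause of the annotation.

The box has width at most $(r+1)2^rh$. The rounds, templates and names contribute to $\log(1/\text{measure})$ a total of at most
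\[
 \sum_{t\ge1}t\,2^r|X_t|+2^rhA^2+2^rhr\log A\le\kappa h.
\]
Hence $\mathcal F$ meets the box, and $\OPT(C)>h$.

\paragraph{Construction time.}
There are at most $n^{5r}$ variables. For large $n$, Lemma~\ref{lem:box} gives at most $2^{\kappa h+O(h^{11/12})}\cdot O(\log n)\le n^2$ clauses. So $C$ has at most $n^{5r+1}$ variables and clauses in total. Since $r$ is an absolute constant, $C$ is constructed in polynomial time.

\begin{proof}[Proof of Theorem~\ref{thm:w1}]
Compute an integer $d=d(k)$ with $g(dm)\ge2(5r+2)\kappa m$, and take $n$ large enough that $n\ge d$ and $h\ge m$. Let $C'$ be the AND of $d$ copies of $C$ on disjoint variables, with parameter $k'=dm$. If $G_0$ has a $k$-clique, then $\OPT(C')\le k'$. Otherwise $\OPT(C')>dh$. The size of $C'$ is $N\le n^{5r+2}$, so the gap is
\[
 \frac hm\ge\frac{\log n}{2\kappa m}\ge\frac{\log N}{2(5r+2)\kappa m}\ge\frac{\log N}{g(k')}.\qedhere
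\]
\end{proof}

\section{A Reduction from Gap 2-CSP to $k$-\SetCover{}}\label{sec:pih}

Fix $\eps\in(0,1)$. Choose a rational number $\eta$ and an integer $r$, and define $\delta$, so that
\begin{equation}\label{eq:constants}
 0<\eta\le\eps/8,\qquad8q\ln(2r)\le\eta^2r,\qquad\delta=(\eta/2)^4/2048.
\end{equation}
These constants depend only on $\eps$. They satisfy $\eta<1/8$, $r\ge65q$, and $4q\le\eta r$.

Let $G_0$ be a $k$-partite graph on $n$ vertices, where $k\ge2r/\eta$ and $n$ is large. It will come from a 2-\CSP{} instance through Lemma~\ref{lem:dense}. Let $G$ be its sparse lift, and put
\[
 m=\binom kr,\qquad\ell=5r\lceil\log n\rceil,\qquad h=m\ell,\qquad T=\lceil\log(\ell/\eta)\rceil.
\]
The number $\ell$ will be the gap. Since $n$ is large, $h\le\log^2n$.

\paragraph{The construction.}
The Boolean variables are again the $r$-cliques of $G$. A \emph{ridge} is an $(r-1)$-clique of $G$. An $r$-clique $x$ \emph{extends} a ridge $b$ \emph{in direction $i$} if $x=b\cup\{v\}$ for a vertex $v$ of type $i$.

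A \emph{schedule} consists of a set $W\subseteq[k]$ of size $r-1$ and a sequence $i_1,\dots,i_T\in[k]$. Write $W_0=W$ and $W_t=W\cup\{i_1,\dots,i_t\}$. An \emph{annotation} for this schedule gives each ridge $b$ a symbol
\[
 (\theta(b),\iota(b))\in\Sigma=\{0,1,\dots,T\}\times([k]\setminus W).
\]
It makes some ridges \emph{active}, with a priority and a direction, by the following rules.
\begin{enumerate}
\item If $\theta(b)=t\ge1$, $\tp(b)\subseteq W_{t-1}$, and $i_t\notin\tp(b)$, then $b$ is active with priority $t$ and direction $i_t$.
\item If (i) does not apply and $\tp(b)=W$, then $b$ is active with priority $0$ and direction $\iota(b)$.
\end{enumerate}
All other ridges are inactive. The clause of the annotation contains $x$ if there is an active ridge $b$ such that $x$ extends $b$ in the direction of $b$, and no active ridge of $x$ has higher priority than $b$.

Let $\mu$ choose $\theta$ and $\iota$ independently. The entry $\iota$ is uniform. The entry $\theta$ equals $t$ with probability $(2r)^{-t}$ for each $t\in[T]$, and equals $0$ otherwise. For each schedule, apply Lemma~\ref{lem:box} with $\Omega$ the set of ridges, width $rh$, and an integer $R$ between $e^{(1+7\eta)\ell}$ and twice this number. Its hypotheses hold for large $n$. Let $C$ be the AND of the resulting clauses over all schedules.

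\paragraph{Completeness.}
Let $K$ be a $k$-clique of $G$, and fix a schedule and an annotation. The ridge of type $W$ inside $K$ is active. Choose an active ridge $b\subseteq K$ of highest priority. Its direction is not in $\tp(b)$, so some $r$-subset of $K$ extends $b$ in this direction. That subset belongs to the clause. Hence $\OPT(C)\le m$.

\paragraph{Soundness.}
We prove the following statement.

\begin{lemma}\label{lem:sound}
If $X$ is a family of at most $h$ $r$-cliques of $G$ and $\val(\bigcup X)\le\delta$, then $X$ does not satisfy $C$.
\end{lemma}
\begin{proof}
It suffices to find a schedule and a box of width at most $rh$ and measure at least $e^{-(1+7\eta)\ell}$, such that $X$ misses the clause of every annotation in the box. Throughout the proof, a \emph{member} is a member of $X$.

\medskip\noindent\emph{Step 1: low and high ridges.}
Repeatedly apply Lemma~\ref{lem:link} with $\gamma=\eta/2$ to the remaining family, and delete all members containing the face it provides, until nothing remains. Let $\tau(x)$ be the face that deletes $x$. A ridge $b\subset x$ is \emph{low in $x$} if it contains $\tau(x)$, and \emph{high in $x$} otherwise. We have two properties.
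\begin{enumerate}[label=(P\arabic*),leftmargin=3em]
\item Each member has at most $q$ high ridges and at least $r-q$ low ridges.
\item Each ridge is low in at most $8k$ members, and these extend it in at most $\eta k/2$ directions.
\end{enumerate}
Property (P1) holds because $|\tau(x)|\le q$. For (P2), suppose that $b$ is low in both $x$ and $x'$. Then $\tau(x)\subseteq x'$ and $\tau(x')\subseteq x$, so $x$ and $x'$ are deleted in the same step. Thus every member in which $b$ is low consists of $b$ and one vertex of the link used in that step. Lemma~\ref{lem:link} now gives (P2).

A direction $i\in[k]$ is \emph{free} for $b$ if $i\notin\tp(b)$ and $b$ is high in every member that extends it in direction $i$. By (P2), at most $\eta k/2+r\le\eta k$ directions are not free for $b$.

A ridge is \emph{popular} if members extend it in more than $\eta k$ directions. By (P2), a popular ridge is high in more than $\eta k/2$ members. By (P1), there are therefore at most $2qh/(\eta k)$ popular ridges.

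\medskip\noindent\emph{Step 2: a branching process.}
Choose a schedule uniformly at random. Let $A_1$ be the set of popular ridges of type $W$. For $t=1,\dots,T$, form $A_{t+1}$ by treating each $b\in A_t$ as follows.
\begin{itemize}
\item If $i_t$ is not free for $b$, put $b$ into $A_{t+1}$.
\item If $i_t$ is free for $b$, we say that $b$ \emph{fires} at time $t$. Each member $x$ that extends $b$ in direction $i_t$ is then \emph{visited} at time $t$. For each such $x$, put into $A_{t+1}$ a low ridge of $x$, chosen uniformly with fresh randomness.
\end{itemize}
By induction, the type of every ridge in $A_t$ is contained in $W_{t-1}$. Also, $A_t$ is independent of $i_t$.

Put $\alpha_t=\max_b\Pr[b\in A_t]$ and $\beta_t=\E|A_t|$. Since $k\binom k{r-1}\ge rm$, we have
\[
 \alpha_1\le\frac k{rm},\qquad\beta_1\le\frac{2qh}{\eta k}\cdot\frac k{rm}=\frac{2q\ell}{\eta r}.
\]
A member $x$ is visited at time $t$ only if one of its high ridges lies in $A_t$ and $i_t$ is the type of the remaining vertex. By (P1), this has probability at most $q\alpha_t/k$. Using (P1) and (P2), we get
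\[
 \alpha_{t+1}\le\eta\alpha_t+8k\cdot\frac{q\alpha_t}{k}\cdot\frac1{r-q}\le\frac{\alpha_t}4,
 \qquad
 \beta_{t+1}\le\eta\beta_t+h\cdot\frac{q\alpha_t}k\le\frac{\beta_t}8+4^{1-t}\,\frac{q\ell}r.
\]
Induction on $t$ gives
\begin{equation}\label{eq:decay}
 \E|A_t|\le2^{-t}\cdot\frac{4q\ell}{\eta r}\qquad(1\le t\le T+1).
\end{equation}
Call an outcome of the process \emph{good} if $A_{T+1}=\emptyset$. By \eqref{eq:decay}, the outcome is good with probability at least $1-2^{-T}\ell\ge1-\eta$. In a good outcome, every ridge in $A_t$ fires at some time $t'\ge t$.

\medskip\noindent\emph{Step 3: the box.}
Given a good outcome, restrict the symbol of each ridge $b$ that lies in a member, as follows.
\begin{enumerate}[label=(\alph*)]
\item If $b$ ever fires, require $\theta(b)$ to be the last time at which it fires.
\item If $b$ never fires, forbid $\theta(b)=t$ for each $t\in[T]$ such that $\tp(b)\subseteq W_{t-1}$ and some member extends $b$ in direction $i_t$.
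\item If $b$ never fires and $\tp(b)=W$, also forbid $\iota(b)=i$ whenever some member extends $b$ in direction $i$.
\end{enumerate}
These restrictions define a box of width at most $rh$. Take any annotation in it. A ridge that fires for the last time at time $t$ is active with priority $t$ and direction $i_t$.

Suppose that a member $x$ extends an active ridge $b$ in the direction of $b$. By (b) and (c), the ridge $b$ fires. Let $t$ be the last time it does so. Then $x$ is visited at time $t$, so some ridge of $x$ lies in $A_{t+1}$. That ridge fires after time $t$, and hence has higher priority than $b$. So no member belongs to the clause.

\medskip\noindent\emph{Step 4: the measure of the box.}
We bound $\ln(1/\text{measure})$ by treating (a), (b) and (c) separately. Forbidding a set of probability $y$ contributes $\ln\frac1{1-y}\le\frac y{1-y}$.

The requirements in (a) contribute at most
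\[
 Z_1=\ln(2r)\sum_{t=1}^Tt\,|A_t|.
\]
In (b), the values forbidden at any one ridge have total probability at most $1/2$. Each forbidden pair $(b,t)$ is witnessed by a member $x$ with $i_t\in\tp(x)\subseteq W_t$, and $(x,t)$ determines $b$. So (b) contributes at most
\[
 Z_2=2\sum_{t=1}^T(2r)^{-t}\,\bigl|\{x\in X:i_t\in\tp(x)\subseteq W_t\}\bigr|.
\]
A ridge in (c) is not popular, because every ridge in $A_1$ fires. Its forbidden directions thus have probability at most $\eta k/(k-r+1)\le2\eta$. So (c) contributes at most
\[
 Z_3=\frac{|\{x\in X:W\subseteq\tp(x)\}|}{(1-2\eta)(k-r+1)}.
\]

The variables $Z_1,Z_2,Z_3$ are defined and nonnegative for all outcomes, good or not. By \eqref{eq:decay} and \eqref{eq:constants},
\[
 \E Z_1\le\frac{8q\ln(2r)}{\eta r}\,\ell\le\eta\ell.
\]
For every schedule, at most $\binom{r+t-2}{r-1}\le r^{t-1}$ of the $m$ sets $I\subseteq[k]$ of size $r$ satisfy $i_t\in I\subseteq W_t$. Exactly $k-r+1$ of them contain $W$. The distribution of the schedule is invariant under permutations of $[k]$. So for each fixed $I$, these two events have probability at most $r^{t-1}/m$ and exactly $(k-r+1)/m$, respectively. As $|X|\le m\ell$, we obtain
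\[
 \E Z_2\le\frac{2\ell}r\le\eta\ell,\qquad\E Z_3\le\frac\ell{1-2\eta}\le(1+3\eta)\ell.
\]
Consequently, some good outcome has
\[
 Z_1+Z_2+Z_3\le\frac{1+5\eta}{1-\eta}\,\ell\le(1+7\eta)\ell.
\]
Its schedule and its box are as required.
\end{proof}

\paragraph{Construction time.}
There are at most $n^{5r}\le e^\ell$ variables and at most $k^{r+T}$ schedules. By Lemma~\ref{lem:box}, the number of clauses is at most
\[
 k^{r+T}\cdot e^{(1+7\eta)\ell}\cdot2^{O((rm\ell)^{11/12})}\cdot O(r\log n).
\]
For fixed $k$, all factors other than $e^{(1+7\eta)\ell}$ are $e^{o(\ell)}$. Hence, for large $n$, the size of $C$ is $N\le e^{(1+8\eta)\ell}$. In particular,
\begin{equation}\label{eq:gap}
 \frac hm=\ell\ge\max\{1,(1-\eps)\ln N\}.
\end{equation}
The construction takes time $n^{O(r)}$, and this exponent depends only on $\eps$.

\begin{proof}[Proof of Theorem~\ref{thm:pih}]
Let $\eps_0$ be a rational constant for which \PIH{} holds. Given a 2-\CSP{} instance $\Gamma$, apply Lemma~\ref{lem:dense} with $\eps_0$, with $\delta$ from \eqref{eq:constants}, and with $k_0=\lceil2r/\eta\rceil$. Pad the resulting graph $G_0$ and construct $C$. If $\Gamma$ is satisfiable, then $G_0$ and $G$ have $k$-cliques, so $\OPT(C)\le m$. If every assignment has value at most $1-\eps_0$, then $\val(V(G_0))\le\delta$. The map $\pi$ sends each transversal of $G$ to a transversal of $G_0$ with at least as many edges, so $\val(V(G))\le\delta$ as well. Lemma~\ref{lem:sound} gives $\OPT(C)>h$, and \eqref{eq:gap} completes the proof.
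\end{proof}

\begin{remark}[Small universes]
Both constructions also work with smaller values of $h$, provided that $h$ exceeds a suitable function of $k$. The number of clauses is then at most $2^{(\kappa+1)h}\log n$ in Section~\ref{sec:w1}, and at most $e^{(1+8\eta)h/m}\log n$ in this section. For universes of size $\rho\log n$, the gaps are thus $\Omega_k(\log\rho)$ and $(1-\eps)\ln\rho$. The latter matches the $(\ln\rho+O(1))$-approximation described in~\cite[Section~1.1]{lz26}.
\end{remark}

\section{A Reduction from $k$-\SetCover{} to Gap 2-CSP}\label{sec:converse}

We recall the reduction of Karthik, Lee, and Manurangsi~\cite{klm24}, in the search form that we need. Fix a rational $\beta\in(0,1)$. Suppose that $k\ge2$ sets cover $U$, and let $U'\subseteq U$ be nonempty. The goal is to find $k$ sets that miss at most a $\beta$ fraction of $U'$.

\paragraph{The construction.}
Put $b=\lceil\log N/\log k\rceil$ and $J=\lceil4\beta^{-2}k\log k\rceil$. Sample $J$ blocks, each consisting of $b$ independent uniform elements of $U'$. By Hoeffding's inequality and a union bound over at most $N^k$ tuples of sets, the following holds with probability at least $1-N^ke^{-\beta^2Jb/2}\ge1-N^{-k}$:
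\begin{equation}\label{eq:sample}
 \text{any $k$ sets that miss at most $\beta Jb/2$ samples miss at most $\beta|U'|$ elements of $U'$.}
\end{equation}
We form one 2-\CSP{} instance $\Gamma_w$ for each array of nonnegative integers $(w_{ij})_{i\in[k],j\in[J]}$ with $\sum_iw_{ij}=b$ for all $j$. It has variables $S_1,\dots,S_k$ that name sets, and variables $y_1,\dots,y_J$ that name maps $[b]\to[k]$. The constraint between $S_i$ and $y_j$ says that $|y_j^{-1}(i)|=w_{ij}$ and that $S_i$ contains the samples of block $j$ indexed by $y_j^{-1}(i)$. We include $\lceil kw_{ij}/b\rceil$ copies of this constraint. There are at most $2kJ$ constraints in total.

\paragraph{Completeness.}
Take a cover by $k$ sets, and assign each sample to one of these sets that contains it. This assignment satisfies $\Gamma_w$ for the corresponding array $w$.

\paragraph{Soundness.}
An assignment of value at least $1-\beta/4$ in any $\Gamma_w$ violates at most $\beta kJ/2$ constraints. So the sum of $w_{ij}$ over the violated pairs $(i,j)$ is at most $\beta Jb/2$. The other pairs account for disjoint groups of covered samples, of sizes $w_{ij}$. Hence at most $\beta Jb/2$ samples are missed, and \eqref{eq:sample} applies.

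\paragraph{Construction time.}
The alphabet has size at most $\max\{N,k^b\}\le kN$. There are at most $(b+1)^{kJ}$ arrays $w$, which is at most $f(k)N$ for a computable function $f$.

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
Assume (i), fix $\eps>0$, and take a rational $0<\beta\le e^{-1/\eps}$. The case $k=1$ is trivial. For $k\ge2$, let $U'$ be the set of elements not yet covered. Run the algorithm from (i), with accuracy $\beta/4$, on every $\Gamma_w$, stopping it if it exceeds its time bound. With constant probability, this gives $k$ sets that miss at most $\beta|U'|$ elements of $U'$. Success can be checked, so repetition makes the failure probability negligible. After at most $\lfloor\eps\ln|U|\rfloor+1$ such rounds, no element is left. This proves (ii).

Statement (ii) implies (iii), because $1+\frac14\ln|U|\le\frac12\ln N$ for $N\ge e^4$, and smaller instances can be solved exactly.

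Finally, assume that (iii) holds for some $\eps$, and let $\eps_0\in(0,1)$ be any rational number. Given a satisfiable instance $\Gamma$, construct $G_0$, $G$ and $C$ as in the proof of Theorem~\ref{thm:pih}. Then $\OPT(C)\le m$. By \eqref{eq:gap}, the algorithm finds a set $X$ of at most $h$ variables that satisfies $C$. By Lemma~\ref{lem:sound}, $\bigcup X$ contains a transversal spanning more than $\delta k^2$ edges. We find one by trying at most $(rh+1)^k$ candidates, which takes FPT time since $h=O_k(\log n)$. Projecting it to $G_0$ and applying Lemma~\ref{lem:dense}(ii) gives an assignment of value greater than $1-\eps_0$. This proves (i).
\end{proof}

\begingroup\small\raggedright
\begin{thebibliography}{GLRSW25}

\bibitem[AYZ95]{ayz}
N.~Alon, R.~Yuster, and U.~Zwick. Color-coding. \emph{J. ACM}, 42(4), 1995.

\bibitem[BKN21]{bkn21}
B.~Bukh, Karthik C.~S., and B.~Narayanan. Applications of random algebraic constructions to hardness of approximation. In \emph{FOCS}, 2021.

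\bibitem[Chv79]{chvatal}
V.~Chv\'atal. A greedy heuristic for the set-covering problem. \emph{Math. Oper. Res.}, 4(3), 1979.

\bibitem[CL16]{cl16}
Y.~Chen and B.~Lin. The constant inapproximability of the parameterized dominating set problem. In \emph{FOCS}, 2016.

\bibitem[Del74]{deligne}
P.~Deligne. La conjecture de Weil. I. \emph{Publ. Math. IH\'ES}, 43:273--307, 1974.

\bibitem[DF99]{df99}
R.~G. Downey and M.~R. Fellows. \emph{Parameterized Complexity}. Springer, 1999.

\bibitem[DS14]{ds14}
I.~Dinur and D.~Steurer. Analytical approach to parallel repetition. In \emph{STOC}, 2014.

\bibitem[Fei98]{feige98}
U.~Feige. A threshold of $\ln n$ for approximating set cover. \emph{J. ACM}, 45(4), 1998.

\bibitem[GLRSW25]{glrsw25}
V.~Guruswami, B.~Lin, X.~Ren, Y.~Sun, and K.~Wu. Parameterized inapproximability hypothesis under ETH. \emph{J. ACM}, 72(5), 2025.

\bibitem[GR26]{gr26}
V.~Guruswami and X.~Ren. Almost optimal FPT inapproximability for $k$-SetCover. arXiv:2609.19685, 2026.

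\bibitem[HS80]{hs80}
J.~Heintz and C.-P. Schnorr. Testing polynomials which are easy to compute. In \emph{STOC}, 1980.

\bibitem[HW07]{hw07}
J.~H\aa stad and A.~Wigderson. The randomized communication complexity of set disjointness. \emph{Theory Comput.}, 3, 2007.

\bibitem[Joh74]{johnson}
D.~S. Johnson. Approximation algorithms for combinatorial problems. \emph{J. Comput. Syst. Sci.}, 9(3), 1974.

\bibitem[Kar26]{k26}
Karthik C.~S. Independent work on parameterized Set Cover, 2026, as reported in~\cite{gr26,lz26}.

\bibitem[KLM19]{klm19}
Karthik C.~S., B.~Laekhanukit, and P.~Manurangsi. On the parameterized complexity of approximating dominating set. \emph{J. ACM}, 66(5), 2019.

\bibitem[KLM24]{klm24}
Karthik C.~S., E.~Lee, and P.~Manurangsi. On equivalence of parameterized inapproximability of $k$-median, $k$-max-coverage, and 2-CSP. arXiv:2407.08917, 2024.

\bibitem[KN21]{kn21}
Karthik C.~S. and I.~Livni Navon. On hardness of approximation of parameterized set cover and label cover: Threshold graphs from error correcting codes. In \emph{SOSA}, 2021.

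\bibitem[Lin18]{lin18}
B.~Lin. The parameterized complexity of the $k$-biclique problem. \emph{J. ACM}, 65(5), 2018.

\bibitem[Lin19]{lin19}
B.~Lin. A simple gap-producing reduction for the parameterized set cover problem. In \emph{ICALP}, 2019.

\bibitem[LRSW23]{lrsw23}
B.~Lin, X.~Ren, Y.~Sun, and X.~Wang. Constant approximating parameterized $k$-SetCover is W[2]-hard. In \emph{SODA}, 2023.

\bibitem[LRSZ20]{lrsz20}
D.~Lokshtanov, M.~S. Ramanujan, S.~Saurabh, and M.~Zehavi. Parameterized complexity and approximability of directed odd cycle transversal. In \emph{SODA}, 2020.

\bibitem[LZ26]{lz26}
B.~Lin and X.~Zheng. Near-logarithmic inapproximability of parameterized Set Cover. arXiv:2609.19623, 2026.

\bibitem[Mos15]{mos15}
D.~Moshkovitz. The projection games conjecture and the NP-hardness of $\ln n$-approximating set-cover. \emph{Theory Comput.}, 11, 2015.

\bibitem[NSS95]{nss95}
M.~Naor, L.~J. Schulman, and A.~Srinivasan. Splitters and near-optimal derandomization. In \emph{FOCS}, 1995.

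\bibitem[Ope26]{openai26}
OpenAI. The exponential time hypothesis is false. Preprint, \url{https://github.com/openai/math}, October 2026.

\bibitem[PY91]{py91}
C.~H. Papadimitriou and M.~Yannakakis. Optimization, approximation, and complexity classes. \emph{J. Comput. Syst. Sci.}, 43(3), 1991.

\bibitem[Rao11]{rao11}
A.~Rao. Parallel repetition in projection games and a concentration bound. \emph{SIAM J. Comput.}, 40(6), 2011.

\end{thebibliography}
\endgroup
\end{document}
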